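\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\ve}{\varepsilon}
\newcommand{\ee}{\mathrm e}
\newcommand{\ini}{\mathrm i}
\newcommand{\fin}{\mathrm f}
\newcommand{\bs}[1]{\boldsymbol{#1}}

\title[Large deviations for the KMP model]
{Hidden energy and dynamical large deviations for the
Kipnis--Marchioro--Presutti model in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A dynamical large deviation functional for the
Kipnis--Marchioro--Presutti model of heat conduction was derived formally
by Bertini, Gabrielli and Lebowitz. We consider the model on the torus of
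dimension $d\ge3$ and prove a large deviation principle for the empirical
energy, with matching bounds on all paths. The rate function differs from
the predicted one even on smooth paths. Indeed, a macroscopic amount of
energy can be hidden on a few insulated sites at a linear cost, and the
exact rate is the value of a convex obstacle problem. We also give a
necessary and sufficient condition for the prediction to be correct on a
given smooth path. The main ingredient is the asymptotics of the Laplace
transform of the energy, which we compute in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Macroscopic fluctuation theory \cite{MFT} assigns to each path of a
diffusive system a cost which depends only on its transport coefficients.
For the exclusion process this description is a theorem \cite{KOV}, whose
proof relies on the fact that local equilibrium fails only with
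super-exponentially small probability.

The basic example of heat conduction to which the theory is applied is the
model of Kipnis, Marchioro and Presutti (KMP) \cite{KMP}, in which
neighboring sites of a lattice share their energy at random. Its dynamical
large deviations were computed, at a formal level, in \cite{BGL}; see also
\cite{PRV}. If the system starts from local equilibrium with inverse
temperature $\beta$, the predicted cost of an energy path $\rho$ is
\begin{equation}\label{mft}
 \mathcal I(\rho)=H(\rho_0)+\mathcal J(\rho),\qquad
 H(\gamma)=\int\big[\beta\gamma-1-\log(\beta\gamma)\big],\qquad
 \mathcal J(\rho)=\iint\rho^2|\nabla b|^2,
\end{equation}
where the field $b$ is determined by
\begin{equation}\label{field}
 \partial_t\rho=\Delta\rho+2\nabla\cdot(\rho^2\nabla b).
\end{equation}
The method of \cite{KOV} does not apply, because it requires the local
replacement of a quadratic function of energies that have only exponential
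tails. The lack of a proof is pointed out in \cite{MMS}, and a different
route for models of this kind is suggested in \cite{GS}. The work closest
to ours is \cite{He2}. There the candidate functional is rewritten through
a linear equation with rough drift, and it is shown that for $d\ge2$
pathological trajectories occur with a finite exponential rate. As far as
we know, no large deviation principle with matching bounds has been proven
for $d\ge2$.

In this paper we solve the problem for $d\ge3$. The guiding idea is taken
from the work of Basile, Benedetto, Bertini and Caglioti \cite{BBBC} on
Kac's walk, which followed the counterexample in \cite{He1}. In that model
a vanishing fraction of the particles can carry a finite fraction of the
energy, and their collisions can be suppressed at no cost. As shown in
\cite{BBBC}, this energy is paid for only once, at time zero and at a
linear rate, and one then has to optimize over its amount.

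For the KMP model on a lattice of side $N$ the corresponding mechanism is
the following. Putting an energy $mN^d$ on the site $x$ has probability
$\exp\{-\beta(x)mN^d\}$. Switching off the bonds around one site for a
macroscopic time has probability $\exp\{-CN^2\}$, and moving the insulated
site along a curve is no more expensive. For $d\ge3$ this cost is
negligible. The energy stored in this way is seen by the empirical measure,
but it is hidden from the heat flow. An observed path $\pi$ can thus be
produced by any path $\rho\le\pi$, which suggests the rate function
\begin{equation}\label{intro}
 I(\pi)=\inf_{\rho\le\pi}\big\{\mathcal I(\rho)+(\pi_0-\rho_0)(\beta)\big\}.
\end{equation}

Our main result is that the large deviation principle holds with the lower
semicontinuous envelope of \eqref{intro}. We compute this envelope as an
obstacle problem which is convex in $\log\rho$. We then show that a smooth
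path satisfies $I(\rho)=\mathcal I(\rho)$ if and only if an explicit number
$\kappa(\rho)$ is nonnegative. For instance, the cost of holding a
nonconstant profile for a time $T$ is given by \eqref{mft} up to an
explicit critical time. Afterwards it is strictly smaller, and it stays
bounded as $T\to\infty$. For $d\le2$ we do not address the full principle,
but we obtain the predicted asymptotics of the generating function and of
the probability of the paths with $\kappa>0$.

The proof uses no replacement lemma. Since $I$ turns out to be convex, it
can be recovered from a Laplace transform, as is the static rate function
in \cite{BBBC}. We express this transform through the transposed dynamics,
which is the opinion model of \cite{DFG} with a source term, and whose
variables are bounded. Its generator is then tested on products of the form
$\prod_x(A_x+h_x)^{-1}$, for which the computation closes. This choice is
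suggested by the $SU(1,1)$ coherent states used in the path integral
approach of \cite{TKL}.

The model and the main theorem are presented in Section~\ref{s:model}.
Section~\ref{s:opt} solves the variational problem associated with the
Laplace transform. The upper and lower bounds are proven in
Sections~\ref{s:up} and~\ref{s:low}, and microcanonical initial data are
treated in Section~\ref{s:micro}. In Section~\ref{s:reg} we compare $I$
with $\mathcal I$.

\section{Large deviations for KMP model with canonical initial data}
\label{s:model}

\subsection*{The model}
Fix $d\ge1$ and $T>0$. Set $\T=\mathbb R^d/\mathbb Z^d$ and
$\Omega=[0,T]\times\T$. Unless otherwise stated, $\int$ and $\iint$ denote
Lebesgue integrals on $\T$ and $\Omega$. For $N\ge3$ let $\T_N\subset\T$ be
the lattice of mesh $1/N$. Its nearest neighbor bonds, each with a fixed
orientation, are denoted by $(x,y)$.

The bonds carry independent Poisson processes of rate $2N^2$, and each ring
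has an independent mark $p$, uniform on $[0,1]$. We call these data the
\emph{clocks}, and denote by $P$ and $E$ their law and expectation. At a
ring of $(x,y)$ the configuration $\xi\in[0,\infty)^{\T_N}$ is updated by
\[
 (\xi_x,\xi_y)\longmapsto\big(p(\xi_x+\xi_y),\,(1-p)(\xi_x+\xi_y)\big).
\]
Given the clocks, the map $\xi(0)\mapsto\xi(t)$ is linear and conserves the
total energy.

Fix a smooth $\beta\colon\T\to(0,\infty)$. We denote by $\mathbb P^N$ the
law of the process when the $\xi_x(0)$ are independent exponential
variables of mean $1/\beta(x)$, independent of the clocks, and by
$\mathbb E^N$ the expectation.

\subsection*{Empirical observables}
We record the energy at the initial time, in space-time, and at the final
time. Accordingly, bold letters denote triples
$\bs g=(g_\ini,g,g_\fin)$ of functions or measures on $\T$, $\Omega$, $\T$.
Operations and inequalities are understood componentwise, integrable
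functions are identified with measures, and
\[
 \langle\bs\pi,\bs g\rangle=\pi_\ini(g_\ini)+\pi(g)+\pi_\fin(g_\fin).
\]
Let $\mathscr S$ be the set of triples $\bs\pi$ of finite positive measures
such that $\pi_\ini$ and $\pi_\fin$ have the same mass
$\mathcal E(\bs\pi)$ and the time marginal of $\pi$ is
$\mathcal E(\bs\pi)\,dt$. We endow $\mathscr S$ with the weak topology. It
is induced by the bounded Lipschitz norm $\|\cdot\|$, whose open balls in
$\mathscr S$ are denoted by $B_\ve(\bs\pi)$. The sets
$\{\mathcal E\le L\}$ are compact. The \emph{empirical energy} is
\[
 \bs\pi^N=\big(\pi^N_0,\;dt\,\pi^N_t,\;\pi^N_T\big)\in\mathscr S,\qquad
 \pi^N_t=N^{-d}\sum_x\xi_x(t)\,\delta_x .
\]

\subsection*{The rate function}
A \emph{regular path} is a strictly positive $\rho\in C^\infty(\Omega)$
such that $\int\rho_t$ does not depend on $t$. We identify it with
$\bs\rho=(\rho_0,\rho,\rho_T)\in\mathscr S$. For such a path \eqref{field}
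has a smooth solution $b$, unique up to a function of time, and
$\mathcal J(\rho)$ and $\mathcal I(\rho)$ are defined by \eqref{mft}.

\begin{definition}
Let $\mathscr B$ be the set of integrable triples $\bs\rho=\ee^{\bs u}$
with $u_\ini,u_\fin\in L^1(\T)$ and
$u\in L^2H^1:=L^2(0,T;H^1(\T))$. For $\theta\in C^1(\Omega;[0,1])$ set
\begin{equation}\label{Jtheta}
 J_\theta(\bs u)=\int(\theta_0u_\ini-\theta_Tu_\fin)
 +\iint\Big[u\,\partial_t\theta+(\theta\nabla u-\nabla\theta)\cdot
 \big((1-\theta)\nabla u+\nabla\theta\big)\Big],
\end{equation}
and define $J\colon\mathscr B\to[0,+\infty]$ by
$J(\bs\rho)=\sup_\theta J_\theta(\log\bs\rho)$.
\end{definition}

The elements of $\mathscr B$ need not conserve the energy. Each $J_\theta$
is convex, because $\theta(1-\theta)\ge0$. If $\rho$ is a regular path,
integration by parts and \eqref{field} give
\begin{equation}\label{JJ}
\begin{split}
 J_\theta(\log\bs\rho)
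 &=\iint\Big[-\frac\theta\rho\,(\partial_t\rho-\Delta\rho)
   -\rho^2\Big|\nabla\frac\theta\rho\Big|^2\Big]\\
 &=\mathcal J(\rho)-\iint\rho^2\Big|\nabla b-\nabla\frac\theta\rho\Big|^2 .
\end{split}
\end{equation}
Thus $J$ is the usual variational expression of $\mathcal J$, with test
fields restricted to lie between $0$ and $1/\rho$. In particular
$J\le\mathcal J$ on regular paths. The rate function is
\begin{equation}\label{I}
 I(\bs\pi)=\inf\big\{H(\rho_\ini)+J(\bs\rho)+(\pi_\ini-\rho_\ini)(\beta)
 \,:\ \bs\rho\in\mathscr B,\ \bs\rho\le\bs\pi\big\},
\end{equation}
with $\inf\emptyset=+\infty$.

\begin{theorem}\label{main}
Let $d\ge3$. The function $I\colon\mathscr S\to[0,+\infty]$ is convex and
has compact level sets. For each closed $C\subset\mathscr S$ and each open
$O\subset\mathscr S$,
\begin{align*}
 \varlimsup_{N\to\infty}N^{-d}\log\mathbb P^N(\bs\pi^N\in C)
 &\le-\inf_CI,\\
 \varliminf_{N\to\infty}N^{-d}\log\mathbb P^N(\bs\pi^N\in O)
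 &\ge-\inf_OI .
\end{align*}
The infimum in \eqref{I} is attained whenever it is finite. Moreover, $I$
is the lower semicontinuous envelope of
\begin{equation}\label{env}
 \bs\pi\mapsto\inf\big\{\mathcal I(\rho)+(\pi_\ini-\rho_0)(\beta)\,:\
 \rho\text{ regular path},\ \bs\rho\le\bs\pi\big\}.
\end{equation}
\end{theorem}

\begin{remark}
The topology of $\mathscr S$ cannot be replaced by the Skorokhod one. The
choice $\bs\rho=\bs1$ in \eqref{I} shows that $I$ is finite on
$\pi_t=dx+\delta_{z(t)}$ for every measurable $z$. By the lower bound,
exponential tightness in the Skorokhod space would force all these paths
to have a c\`adl\`ag version.
\end{remark}

In the proof it is convenient to remove $\beta$. Let $\mathbb Q^N$ be the
product of the Lebesgue measure for $\xi(0)\in[0,\infty)^{\T_N}$ and of
$P$. Set
\[
 S_\theta(\bs u)=J_\theta(\bs u)-\int(1+u_\ini),\qquad
 S(\bs\rho)=\sup_\theta S_\theta(\log\bs\rho),\qquad
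 R(\bs\pi)=\inf_{\bs\rho\in\mathscr B,\ \bs\rho\le\bs\pi}S(\bs\rho).
\]
Then
\begin{equation}\label{PQ}
 \frac{d\mathbb P^N}{d\mathbb Q^N}
 =\ee^{-N^d\pi^N_0(\beta)}\prod_x\beta(x),\qquad
 I(\bs\pi)=R(\bs\pi)+\pi_\ini(\beta)-\int\log\beta .
\end{equation}

\section{Optimal paths}\label{s:opt}

In this section and in the next one $d\ge1$ is arbitrary. Let $\mathscr G$
be the set of triples of smooth, strictly positive functions. For
$\bs g\in\mathscr G$ and $\bs\pi\in\mathscr S$ define
\begin{equation}\label{F}
 F(\bs g)=\inf_{\bs\rho\in\mathscr B}
 \big\{S(\bs\rho)+\langle\bs\rho,\bs g\rangle\big\},\qquad
 R^*(\bs\pi)=\sup_{\bs g\in\mathscr G}
 \big\{F(\bs g)-\langle\bs\pi,\bs g\rangle\big\}.
\end{equation}
Since $\bs g$ is positive, $R^*\le R$. The Hamilton equations of the first
problem take the symmetric form
\begin{equation}\label{ham}
 \begin{cases}
 \phantom{-}\partial_ta=\Delta a-2\rho|\nabla a|^2+g,&a_0=g_\ini,\\
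 -\partial_tb=\Delta b-2\rho|\nabla b|^2+g,&b_T=g_\fin,
 \end{cases}
 \qquad\rho=\frac1{a+b}.
\end{equation}
The following statement is proven in Appendix~\ref{app}.

\begin{proposition}\label{exist}
For each $\bs g\in\mathscr G$ the system \eqref{ham} has a strictly
positive solution $a,b\in C^\infty(\Omega)$.
\end{proposition}

\begin{lemma}\label{opt}
Let $(a,b)$ be such a solution. Then $\rho$ is a regular path,
$J(\bs\rho)=\mathcal J(\rho)$, and $\bs\rho$ is the unique minimizer for
$F(\bs g)$. Moreover
\begin{equation}\label{Fvalue}
 F(\bs g)=-\int\log\rho_T+\iint\rho^2|\nabla a|^2,
\end{equation}
and for every $\bs g'\in\mathscr G$
\begin{equation}\label{diff}
 \langle\bs\rho,\bs g\log(\bs g'/\bs g)\rangle\le F(\bs g')-F(\bs g)
 \le\langle\bs\rho,\bs g'-\bs g\rangle .
\end{equation}
\end{lemma}

We denote this path by $\bs\rho^{\bs g}$. By \eqref{diff}, $F$ is
differentiable at $\bs g$, with derivative $\bs\rho^{\bs g}$.

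\begin{proof}
Since $\nabla\rho=-\rho^2\nabla(a+b)$, equations \eqref{ham} give
\[
 \partial_t\rho=-\rho^2\partial_t(a+b)
 =\nabla\cdot\big(\rho^2\nabla(b-a)\big)
 =\Delta\rho+2\nabla\cdot(\rho^2\nabla b).
\]
Hence $\rho$ is regular, with field $b$, and
\begin{equation}\label{entropy}
 \frac d{dt}\int\log\rho=\int(a+b)\,\partial_t\rho
 =\int\rho^2\big(|\nabla a|^2-|\nabla b|^2\big).
\end{equation}
Set $\theta=\rho b$, so that $1-\theta=\rho a$ and $0\le\theta\le1$. By
\eqref{JJ}, $J(\bs\rho)=J_\theta(\log\bs\rho)=\mathcal J(\rho)$. We have
$\partial_t\theta=\rho^2(a\,\partial_tb-b\,\partial_ta)$ and
\[
 \nabla\cdot\big(\rho^2\nabla(ab)\big)
 =\rho^2\big[a(\Delta b-2\rho|\nabla b|^2)
 +b(\Delta a-2\rho|\nabla a|^2)\big].
\]
By \eqref{ham} the sum of these two expressions is $-g\rho$. Therefore
\begin{equation}\label{key}
 \iint\big[v\,\partial_t\theta-\rho^2\nabla(ab)\cdot\nabla v\big]
 =-\iint g\rho v,\qquad v\in L^2H^1 .
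\end{equation}
For $u=\log\rho$ the two factors of the scalar product in \eqref{Jtheta}
are $-\rho\nabla b$ and $-\rho\nabla a$. Furthermore
$1-\theta_0=\rho_0g_\ini$ and $\theta_T=\rho_Tg_\fin$. Expanding
\eqref{Jtheta} and using \eqref{key}, for
$\bs\rho\,\ee^{\bs v}\in\mathscr B$ we get
\begin{equation}\label{tangent}
 S(\bs\rho\,\ee^{\bs v})\ge S_\theta(\log\bs\rho+\bs v)
 =S(\bs\rho)-\langle\bs\rho,\bs g\bs v\rangle
 +\iint\theta(1-\theta)|\nabla v|^2 .
\end{equation}
It follows that
\[
 S(\bs\rho\,\ee^{\bs v})+\langle\bs\rho\,\ee^{\bs v},\bs g'\rangle
 \ge S(\bs\rho)+\langle\bs\rho,\bs g\rangle
 +\langle\bs\rho,\bs g'\ee^{\bs v}-\bs g-\bs g\bs v\rangle .
\]
For $\bs g'=\bs g$ this shows that $\bs\rho$ is the unique minimizer.
Pointwise minimization in $\bs v$ gives the first inequality in
\eqref{diff}, and the second one follows from the definition of $F$.
Finally, \eqref{key} with $v=1$ yields $\langle\bs\rho,\bs g\rangle=1$.
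Thus $F(\bs g)=\mathcal J(\rho)-\int\log\rho_0$, which is \eqref{Fvalue} by
\eqref{entropy}.
\end{proof}

\begin{lemma}\label{lsc}
The function $R$ is lower semicontinuous, and the infimum that defines it
is attained whenever it is finite.
\end{lemma}

\begin{proof}
Let $\bs\pi^n\to\bs\pi$, and let $\bs\rho^n=\ee^{\bs u^n}\le\bs\pi^n$ with
$\sup_nS(\bs\rho^n)<\infty$. It suffices to find $\bs\rho\le\bs\pi$ in
$\mathscr B$ with $S(\bs\rho)\le\varlimsup_nS(\bs\rho^n)$.

By Jensen's inequality, $\int u^n_\ini$, $\int u^n_\fin$ and, for a.e.\
$t$, $\int u^n_t$ are uniformly bounded above. The choice $\theta=1/2$
shows that $\iint|\nabla u^n|^2$ is bounded, and that $\int u^n_\ini$ and
$\int u^n_\fin$ are bounded below. Next choose
$\theta_t=\int_t^T\chi(s)\,ds$, where $\chi$ is any smooth probability
density on $[0,T]$. This gives $\int u^n_t\ge-1-S(\bs\rho^n)$ for a.e.\
$t$. By the Poincar\'e inequality $u^n$ is bounded in $L^2H^1$, so along a
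subsequence it converges weakly to some $u$. By convexity
$\iint\phi\,\ee^u\le\pi(\phi)$ for each continuous $\phi\ge0$, that is,
$\ee^u\le\pi$.

Let $\rho_\ini$ be the density of the absolutely continuous part of
$\pi_\ini$. For continuous $w\ge0$ and $\phi>0$, the inequality
$\log r\le\phi r-1-\log\phi$ gives
\[
 \varlimsup_n\int w\,u^n_\ini\le\pi_\ini(w\phi)-\int w\,(1+\log\phi).
\]
By Lusin's theorem this extends to Borel functions $\phi$ with values in
$[\ve,1/\ve]$. Take $\phi=\ve$ on a Lebesgue null set carrying the singular
part of $\pi_\ini$, and $\phi=(\rho_\ini^{-1}\vee\ve)\wedge\ve^{-1}$
elsewhere. As $\ve\downarrow0$ we get
$\varlimsup_n\int w\,u^n_\ini\le\int w\log\rho_\ini$. In particular
$\log\rho_\ini\in L^1$. The same argument applies at the final time, so
$\bs\rho=(\rho_\ini,\ee^u,\rho_\fin)\in\mathscr B$.

The space-time integral in \eqref{Jtheta} is weakly lower semicontinuous on
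$L^2H^1$, while $u_\ini$ and $u_\fin$ enter $S_\theta$ with nonpositive
coefficients. Hence
$S_\theta(\log\bs\rho)\le\varlimsup_nS(\bs\rho^n)$ for every $\theta$.
\end{proof}

\section{Proof of the upper bound}\label{s:up}

The upper bound is a consequence of the next result.

\begin{theorem}\label{laplace}
Let $d\ge1$ and $\bs g\in\mathscr G$, and set
$Z_N(\bs g)=\mathbb Q^N\big(\ee^{-N^d\langle\bs\pi^N,\bs g\rangle}\big)$.
Then
\[
 \lim_{N\to\infty}N^{-d}\log Z_N(\bs g)=-F(\bs g).
\]
\end{theorem}

Indeed, by Chebyshev's inequality and optimization over $\bs g$, it implies
\begin{equation}\label{locup}
 \lim_{\ve\downarrow0}\varlimsup_{N\to\infty}N^{-d}\log
 \mathbb Q^N\big(\bs\pi^N\in B_\ve(\bs\pi)\big)\le-R^*(\bs\pi),
 \qquad\bs\pi\in\mathscr S,
\end{equation}
and we shall see in Section~\ref{s:low} that $R^*=R$. In the rest of this
section $\bs g$ is fixed, $a,b,\rho$ are as in Lemma~\ref{opt}, and
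$\theta=\rho b$. Constants do not depend on $N$.

\subsection*{The dual process}
Given the clocks, we define $h(t)\in\mathbb R^{\T_N}$ backward in time. Set
$h_x(T)=g_\fin(x)$, and let $-\partial_th_x=g(t,x)$ between rings. If
$(x,y)$ rings at time $t$ with mark $p$, set $h(t-)=h(t)^{x,y,p}$, where
$h^{x,y,p}$ is obtained from $h$ by replacing both $h_x$ and $h_y$ with
$ph_x+(1-p)h_y$. Then $h$ takes values in the interval
\[
 U=[\min g_\fin,\ \max g_\fin+T\max g]\subset(0,\infty).
\]
We also regard $h$ as a function on $\Omega$, constant in space on the
cubes of side $1/N$ centered at the lattice points.

The sum $\sum_xh_x(t)\xi_x(t)$ does not change at the rings, and between
rings its derivative is $-\sum_xg(t,x)\xi_x(t)$. Hence
$N^d\langle\bs\pi^N,\bs g\rangle=\sum_x[g_\ini(x)+h_x(0)]\,\xi_x(0)$.
Integrating over $\xi(0)$, for each event $\mathcal A$ that depends only on
the clocks we get
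\begin{equation}\label{dual}
 \mathbb Q^N\big(\ee^{-N^d\langle\bs\pi^N,\bs g\rangle}1_{\mathcal A}\big)
 =E(G\,1_{\mathcal A}),\qquad G=\prod_x\frac1{g_\ini(x)+h_x(0)} .
\end{equation}

Read backward in time, $h$ is a Markov process with bounded jump rate. For
a smooth function $\Phi$ on $[0,T]\times U^{\T_N}$, the standard
exponential martingale (compare \cite[App.~1, \S7]{KL}) thus gives
\begin{equation}\label{mart}
 E\exp\Big\{\Phi(0,h(0))-\Phi(T,h(T))
 -\int_0^T\mathcal H\Phi(t,h(t))\,dt\Big\}=1,
\end{equation}
where
\begin{equation}\label{Ham}
 \mathcal H\Phi=-\partial_t\Phi+\sum_xg(t,x)\,\partial_{h_x}\Phi
 +2N^2\sum_{(x,y)}\int_0^1
 \big[\ee^{\Phi(t,h^{x,y,p})-\Phi(t,h)}-1\big]dp .
\end{equation}

Let $\mathscr A$ be the set of strictly positive $A\in C^\infty(\Omega)$
with $A_0=g_\ini$. For $A\in\mathscr A$ and a measurable
$h\colon\Omega\to U$ define
\[
 \Gamma_A(h)=\int\log(A_T+g_\fin)
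 -\iint\Big[\frac{\partial_tA-\Delta A-g}{A+h}
 +\frac{|\nabla A|^2}{(A+h)^2}\Big].
\]
This quantity is continuous in $h\in L^2(\Omega;U)$ and in
$A\in C^2(\Omega)$. For lattice functions set also
\[
 D(h)=N^{2-d}\int_0^T\sum_{(x,y)}(h_x-h_y)^2\,dt .
\]
The proof of Theorem~\ref{laplace} rests on three lemmata.

\begin{lemma}\label{bond}
Let $A\in\mathscr A$ and $\Phi(t,h)=-\sum_x\log(A(t,x)+h_x)$. Then each
bond contributes $O(N)$ to \eqref{Ham}, and the exponential in \eqref{mart}
equals
\[
 G\exp\big\{N^d\Gamma_A(h)-r_N+O(N^{d-1})\big\},\qquad
 0\le r_N\le CN^{d-2}D(h).
\]
The errors are uniform with respect to the clocks.
\end{lemma}

\begin{lemma}\label{tight}
For each $\ell>0$ there are $L,C<\infty$ and sets $K_N\subset\{D\le L\}$ of
$U$-valued lattice functions with the following properties. First,
$P(h\notin K_N)\le C\ee^{-\ell N^d}$. Second, every sequence
$h^n\in K_{N_n}$ with $N_n\to\infty$ has a subsequence that converges in
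$L^2(\Omega)$ to an element of $L^2H^1$.
\end{lemma}

\begin{lemma}\label{saddle}
For every measurable $h\colon\Omega\to U$ we have
$\Gamma_a(h)\le F(\bs g)$. If moreover $h\in L^2H^1$, then
$\sup_{A\in\mathscr A}\Gamma_A(h)\ge F(\bs g)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{bond}]
Fix $t$ and a bond, write $A_x=A(t,x)$, and set
\[
 X=(A_x+h_x)(A_y+h_y),\qquad Y=(A_y+h_x)(A_x+h_y),\qquad
 \lambda_{xy}=\log(X/Y).
\]
Since $X-Y=(A_y-A_x)(h_x-h_y)$, we have
$|\lambda_{xy}|\le CN^{-1}|h_x-h_y|$. With $m=ph_x+(1-p)h_y$, a partial
fraction decomposition gives
\[
 \int_0^1\ee^{\Phi(t,h^{x,y,p})-\Phi(t,h)}dp
 =\int_0^1\frac{X\,dp}{(A_x+m)(A_y+m)}
 =\frac{X\log(X/Y)}{X-Y}=\frac{\lambda_{xy}}{1-\ee^{-\lambda_{xy}}},
\]
with value $1$ if $X=Y$. Now
\[
 0\le\frac\lambda{1-\ee^{-\lambda}}-1-\frac\lambda2
 =\frac\lambda2\coth\frac\lambda2-1\le\frac{\lambda^2}{12}.
\]
The contribution of the bond to \eqref{Ham} is therefore
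$N^2\lambda_{xy}$, plus a remainder between $0$ and $C(h_x-h_y)^2$. We let
$r_N$ be the time integral of the sum of these remainders. Grouping the
logarithms that contain $h_x$ and expanding $A$ by Taylor's formula,
\begin{align*}
 N^2\sum_{(x,y)}\lambda_{xy}
 &=N^2\sum_x\sum_{y\sim x}\log\frac{A_x+h_x}{A_y+h_x}\\
 &=\sum_x\Big[-\frac{\Delta A(t,x)}{A_x+h_x}
 +\frac{|\nabla A(t,x)|^2}{(A_x+h_x)^2}\Big]+O(N^{d-1}).
\end{align*}
The first two terms in \eqref{Ham} add up to
$\sum_x(\partial_tA-g)(t,x)/(A_x+h_x)$. Replacing sums by integrals
produces a further error $O(N^{d-1})$. Since $\ee^{\Phi(0,h(0))}=G$, the
statement follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{tight}]
First take $\Phi=-\frac12\sum_x\log h_x$. With $z=\frac12\log(h_x/h_y)$,
the integral over $p$ in \eqref{Ham} equals $z/\sinh z-1$, which is at most
$-c(h_x-h_y)^2$ for some $c>0$. The term containing $g$ is negative, and
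$|\Phi|\le CN^d$. Thus \eqref{mart} gives $E\,\ee^{cN^dD}\le\ee^{CN^d}$,
and we can choose $L$ such that $P(D>L)\le\ee^{-\ell N^d}$.

Let $\{\varphi_j\}_{j\ge1}$ be the real trigonometric basis of $L^2(\T)$,
and let $\omega_k$, $k\ge1$, be the $k$-th positive zero of
$\omega\mapsto\sin(\omega T)$. Set
$\hat h_{j,k}=\iint h\,\varphi_j\cos(\omega_kt)$. We now take
\[
 \Phi=\pm N^d\sin(\omega_kt)\int\varphi_jh,
\]
which vanishes at $t=0$ and $t=T$. Its jump at the bond $(x,y)$ is bounded
by $C|h_x-h_y|$, and the mean of this jump over $p$ is bounded by
$C_jN^{-1}|h_x-h_y|$. Expanding the exponential to second order, we get
\[
 \int_0^T\mathcal H\Phi\,dt\le N^d\big[\mp\omega_k\hat h_{j,k}
 +C_j(1+D)\big],
\]
with $C_j$ independent of $k$. By \eqref{mart} and Chebyshev's inequality,
the bound
\begin{equation}\label{modes}
 \omega_k|\hat h_{j,k}|\le C_j(1+D)+\ell+j+k^{1/4}
\end{equation}
fails with probability at most $2\exp\{-\ell N^d-j-k^{1/4}\}$. Let $K_N$ be
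the set on which $D\le L$ and \eqref{modes} holds for all $j,k\ge1$. A
union bound gives the first property.

On $K_N$ we have $|\hat h_{j,k}|\le C'_jk^{-3/4}$, which is square summable
in $k$. Since $h$ is bounded, each spatial Fourier coefficient of $h$ lies
in a fixed compact subset of $L^2(0,T)$. Hence, for a fixed spatial
mollifier $\jmath_\ve$, the functions $\jmath_\ve*h$ lie in a fixed compact
subset of $L^2(\Omega)$. On the other hand, $D\le L$ implies
\[
 \iint|h(t,x+z)-h(t,x)|^2\le CL\,(|z|+N^{-1})^2 .
\]
Thus $\|h-\jmath_\ve*h\|_{L^2}\le C(\ve+N^{-1})$, which gives a convergent
subsequence. The same bound on translations shows that the limit belongs
to $L^2H^1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{saddle}]
By \eqref{ham} and \eqref{Fvalue},
\[
 \Gamma_a(h)=F(\bs g)-\iint|\nabla a|^2\Big(\frac1{a+h}-\rho\Big)^2,
\]
which proves the first statement. If $h\in L^2H^1$, an integration by parts
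gives
\begin{equation}\label{Gamma}
 \Gamma_A(h)=\int\log(A_T+b_T)+\iint\Big[\frac{g-\partial_tA}{A+h}
 +\frac{\nabla A\cdot\nabla h}{(A+h)^2}\Big].
\end{equation}
Write $h=b\,\ee^v$, with $v\in L^\infty\cap L^2H^1$. We would like to choose
$A=a\,\ee^v$. As $v$ has no regularity in time, we use the regularization
of Landes \cite{La} and set
\[
 A=a\,\ee^\alpha,\qquad\alpha_t=\int_0^tn\,\ee^{-n(t-s)}v_s\,ds .
\]
Then $\alpha_0=0$, $\partial_t\alpha=n(v-\alpha)$,
$\|\alpha\|_\infty\le\|v\|_\infty$, and $\alpha\to v$ in $L^2H^1$ as
$n\to\infty$.

For fixed $n$, replace $v$ in the definition of $\alpha$ by uniformly
bounded smooth functions that converge to $v$ in $L^2H^1$. This produces
elements of $\mathscr A$ along which $\alpha$, $\partial_t\alpha$,
$\nabla\alpha$ and $\alpha_T$ converge in $L^2$. Hence the right hand side
of \eqref{Gamma}, evaluated at $A=a\,\ee^\alpha$, is a lower bound for
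$\sup_{\mathscr A}\Gamma_A(h)$.

The difference
\[
 \frac A{A+h}-(1-\theta)=\frac a{a+b\,\ee^{v-\alpha}}-\frac a{a+b}
\]
has the sign of $\alpha-v$, which is that of $-\partial_t\alpha$. Therefore
\[
 -\iint\frac{A\,\partial_t\alpha}{A+h}\ge-\iint(1-\theta)\,\partial_t\alpha
 =-\int(1-\theta_T)\alpha_T-\iint\alpha\,\partial_t\theta .
\]
By concavity of the logarithm,
$\log(A_T+b_T)\ge-\log\rho_T+(1-\theta_T)\alpha_T$. The terms containing
$\alpha_T$ cancel, so the right hand side of \eqref{Gamma} is at least
\[
 -\int\log\rho_T+\iint\Big[\frac{g-\ee^\alpha\partial_ta}{A+h}
 -\alpha\,\partial_t\theta+\frac{\nabla A\cdot\nabla h}{(A+h)^2}\Big].
\]
As $n\to\infty$ this converges to
\[
 -\int\log\rho_T+\iint\Big[g\rho\,\ee^{-v}-\rho\,\partial_ta
 -v\,\partial_t\theta
 +\rho^2(\nabla a+a\nabla v)\cdot(\nabla b+b\nabla v)\Big].
\]
The equation for $a$ gives
$\int(\rho^2\nabla a\cdot\nabla b-\rho\,\partial_ta)
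=\int(\rho^2|\nabla a|^2-g\rho)$. Using also \eqref{key} and
\eqref{Fvalue}, the last display equals
\[
 F(\bs g)+\iint\big[g\rho\,(\ee^{-v}-1+v)+\rho^2ab\,|\nabla v|^2\big]
 \ge F(\bs g).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{laplace}]
By \eqref{dual}, $Z_N(\bs g)=E(G)$. Apply Lemma~\ref{bond} with $A=a$.
Since $r_N\ge0$ and $\Gamma_a\le F(\bs g)$, identity \eqref{mart} yields
\begin{equation}\label{Zlow}
 E(G)\ge\exp\{-N^dF(\bs g)-CN^{d-1}\}.
\end{equation}

For the converse, fix $\ve,\ell>0$ and a sequence $\{A^i\}$ that is dense
in $\mathscr A$ for the $C^2$ norm. We claim that there is $n$ such that
\[
 \max_{i\le n}\Gamma_{A^i}(h)>F(\bs g)-\ve
 \qquad\text{for all $N\ge n$ and $h\in K_N$}.
\]
Otherwise Lemma~\ref{tight} would produce a $U$-valued $h\in L^2H^1$ with
$\Gamma_{A^i}(h)\le F(\bs g)-\ve$ for all $i$, contradicting
Lemma~\ref{saddle}. By \eqref{mart} and Lemma~\ref{bond}, the expectation
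of $G$ on the event $\{D\le L,\ \Gamma_{A^i}>F(\bs g)-\ve\}$ is at most
$\exp\{-N^d(F(\bs g)-\ve)+O(N^{d-1})\}$. Therefore
\[
 E(G)\le n\,\ee^{-N^d(F(\bs g)-\ve)+O(N^{d-1})}
 +C(\min g_\ini)^{-N^d}\ee^{-\ell N^d}.
\]
We conclude by taking $\ell$ large, then $N\to\infty$ and
$\ve\downarrow0$.
\end{proof}

\section{Proof of the lower bound}\label{s:low}

We first obtain the lower bound at the paths $\bs\rho^{\bs g}$, by the
tilting argument of the G\"artner--Ellis theorem. We then add hidden energy
to them, and finally show that the resulting paths are dense in the
appropriate sense.

A sequence of events $\mathcal A_N$ depending only on the clocks is called
\emph{free} if
\[
 \varliminf_{N\to\infty}N^{-d}\log\mathbb Q^N
 \big(\ee^{-N^d\langle\bs\pi^N,\bs g\rangle}1_{\mathcal A_N}\big)
 \ge-F(\bs g)\qquad\text{for all }\bs g\in\mathscr G .
\]
By Theorem~\ref{laplace}, the sure event is free in every dimension.

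\begin{lemma}\label{tilt}
Let $\{\mathcal A_N\}$ be free, $\bs g\in\mathscr G$ and $\ve>0$. Then
\[
 \varliminf_{N\to\infty}N^{-d}\log\mathbb Q^N
 \big(\bs\pi^N\in B_\ve(\bs\rho^{\bs g}),\ \mathcal A_N\big)
 \ge-S(\bs\rho^{\bs g}).
\]
\end{lemma}

\begin{proof}
Write $\bs\rho=\bs\rho^{\bs g}$. The complement of $B_\ve(\bs\rho)$ is
covered by finitely many sets of the form
$V=\{\bs\pi:\langle\bs\pi-\bs\rho,\bs f\rangle\le-\delta\}$, with $\bs f$
smooth and $\delta>0$. For small $s>0$ we have
$\bs g+s\bs f\in\mathscr G$. Theorem~\ref{laplace} and \eqref{diff} then
give
\begin{align*}
 \varlimsup_NN^{-d}\log\mathbb Q^N
 \big(\ee^{-N^d\langle\bs\pi^N,\bs g\rangle}1_V(\bs\pi^N)\big)
 &\le s\langle\bs\rho,\bs f\rangle-s\delta-F(\bs g+s\bs f)\\
 &\le-F(\bs g)-s\delta+Cs^2<-F(\bs g).
\end{align*}
Hence the inequality that defines free events still holds after
intersecting $\mathcal A_N$ with $\{\bs\pi^N\in B_\ve(\bs\rho)\}$. On this
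event $\langle\bs\pi^N,\bs g\rangle\ge\langle\bs\rho,\bs g\rangle-C\ve$.
The limit in the statement is thus at least
$\langle\bs\rho,\bs g\rangle-F(\bs g)-C\ve=-S(\bs\rho)-C\ve$. Since it is
nondecreasing in $\ve$, the term $C\ve$ can be dropped.
\end{proof}

\subsection*{Insulated sites}
The assumption $d\ge3$ enters only through the next lemma. We write
$\bs\pi^N[\zeta]$ for the empirical energy of the process started from the
configuration $\zeta$.

\begin{lemma}\label{insul}
Let $d\ge3$, $\bs\sigma\in\mathscr S$ and $\ve>0$. There are deterministic
configurations $\zeta^N$ and a free sequence $\{\mathcal A_N\}$ such that,
for $N$ large, $\bs\pi^N[\zeta^N]\in B_\ve(\bs\sigma)$ on $\mathcal A_N$.
\end{lemma}

\begin{proof}
\emph{Step 1. Reduction to point masses.}
Let $e=\mathcal E(\bs\sigma)$. Split $[0,T]$ into short intervals and
replace $\sigma$ on each of them by its time average. Approximate these
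averages, as well as $\sigma_\ini$ and $\sigma_\fin$, by sums of $K$ point
masses of weight $e/K$. Finally, join consecutive positions by moving the
points linearly during very short time windows. We obtain Lipschitz curves
$z_1,\dots,z_K\colon[0,T]\to\T$ such that the triple associated with the
path $\frac eK\sum_k\delta_{z_k(t)}$ belongs to $B_{\ve/2}(\bs\sigma)$. The
range of each $z_k-z_l$ is Lebesgue null. After small generic translations
of the curves, we can thus assume that $z_k(t)\ne z_l(t)$ for all $t$ and
all $k\ne l$.

\smallskip\noindent\emph{Step 2. The event.}
Divide $[0,T]$ into $MN$ equal slots. If the integer $M$ is large enough,
independently of $N$, for each $k$ there are lattice sites
$x_k^0,\dots,x_k^{MN}$ with the following two properties: $x_k^{i-1}$ and
$x_k^i$ are equal or adjacent, and both are within $C/N$ of $z_k(t)$ during
the $i$-th slot. The bonds that contain $x_k^{i-1}$ or $x_k^i$ are called
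\emph{controlled} during that slot. There are at most $4d$ of them for each
$k$, and for $N$ large different values of $k$ give disjoint sets of bonds.

Let $\mathcal A_N$ be the event that, for all $k$ and $i$, these bonds
behave as follows during the $i$-th slot. If $x_k^{i-1}=x_k^i$, none of
them rings. Otherwise there is exactly one ring, it occurs on the bond
joining $x_k^{i-1}$ and $x_k^i$, and its mark assigns to $x_k^i$ a fraction
at least $1-N^{-2}$ of the energy. These $KMN$ requirements are
independent. The mean number of rings of a bond in a slot is $2NT/M$, so
each requirement has probability at least $\ee^{-CN}$. Hence
\begin{equation}\label{cheap}
 P(\mathcal A_N)\ge\ee^{-CN^2}.
\end{equation}
Let $\zeta^N$ have energy $eN^d/K$ at each site $x_k^0$, and zero
elsewhere. On $\mathcal A_N$, at every time $t$ and for each $k$, an energy
at least $(1-N^{-2})^{MN}eN^d/K$ sits within $C/N$ of $z_k(t)$. Since the
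total energy is $eN^d$, it follows that
$\bs\pi^N[\zeta^N]\in B_\ve(\bs\sigma)$ for $N$ large.

\smallskip\noindent\emph{Step 3. The event is free.}
Fix $\bs g\in\mathscr G$, and condition on a realization in $\mathcal A_N$
of the controlled part of the clocks. The remaining part is still Poisson.
Thus \eqref{mart} holds for the conditional expectation after two changes:
the controlled bonds are omitted from \eqref{Ham}, and the jumps of $\Phi$
at the prescribed rings are subtracted from the exponent.

Take $\Phi$ as in Lemma~\ref{bond}, with $A=a$. At each time at most $4dK$
bonds are omitted, and each contributes $O(N)$. There are at most $KMN$
prescribed rings, and each changes $\Phi$ by $O(1)$. The exponent is
therefore modified by $O(N)$, so that \eqref{Zlow} holds, with another
constant, for $E(G\,|\,\mathcal A_N)$. Since $N^2=o(N^d)$, we conclude by
\eqref{dual} and \eqref{cheap}.
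\end{proof}

\begin{proposition}\label{add}
Let $d\ge3$, $\bs g\in\mathscr G$, $\bs\sigma\in\mathscr S$ and $\ve>0$.
Then
\[
 \varliminf_{N\to\infty}N^{-d}\log\mathbb Q^N
 \big(\bs\pi^N\in B_{2\ve}(\bs\rho^{\bs g}+\bs\sigma)\big)
 \ge-S(\bs\rho^{\bs g}).
\]
\end{proposition}

\begin{proof}
Take $\zeta^N$ and $\mathcal A_N$ from Lemma~\ref{insul}. By linearity,
$\bs\pi^N[\xi+\zeta^N]=\bs\pi^N[\xi]+\bs\pi^N[\zeta^N]$. The translation
$\xi\mapsto\xi+\zeta^N$ maps $[0,\infty)^{\T_N}$ into itself and preserves
the Lebesgue measure. Hence, for $N$ large,
\[
 \mathbb Q^N\big(\bs\pi^N\in B_{2\ve}(\bs\rho^{\bs g}+\bs\sigma)\big)
 \ge\mathbb Q^N\big(\bs\pi^N\in B_\ve(\bs\rho^{\bs g}),\ \mathcal A_N\big),
\]
and Lemma~\ref{tilt} applies.
\end{proof}

\subsection*{Approximating paths}

\begin{proposition}\label{dense}
Let $\bs\pi\in\mathscr S$ with $R^*(\bs\pi)<\infty$. There are
$\bs g^n\in\mathscr G$ and $\bs\sigma^n\in\mathscr S$ such that
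$\bs\rho^{\bs g^n}+\bs\sigma^n\to\bs\pi$ and
$\varlimsup_nS(\bs\rho^{\bs g^n})\le R^*(\bs\pi)$.
\end{proposition}

\begin{proof}
Fix $\delta>0$ and set $\bs\pi^\delta=\bs\pi+\delta\bs1\in\mathscr S$. Let
$\{\psi_k\}$ and $\{\chi_l\}$ be finite smooth partitions of unity on $\T$
and $[0,T]$, made of nonzero, nonnegative functions whose supports have
diameter at most $\delta$. Enumerate as $\{\bs\varphi_j\}$ the triples
$(\psi_k,0,0)$, $(0,\chi_l\psi_k,0)$ and $(0,0,\psi_k)$. For $c=(c_j)$ with
all $c_j\ge\delta$, set $\bs g_c=\sum_jc_j\bs\varphi_j\in\mathscr G$ and
\[
 f(c)=F(\bs g_c)-\langle\bs\pi^\delta,\bs g_c\rangle
 \le R^*(\bs\pi)-\delta\langle\bs1,\bs g_c\rangle .
\]
By \eqref{diff} the function $f$ is differentiable, and it tends to
$-\infty$ as $|c|\to\infty$. Let $c$ be a maximizer and
$\bs\rho=\bs\rho^{\bs g_c}$. The optimality conditions are
\[
 m_j:=\langle\bs\pi^\delta-\bs\rho,\bs\varphi_j\rangle\ge0,\qquad
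 m_j=0\ \text{ if }c_j>\delta .
\]
Consequently
\[
 S(\bs\rho)=F(\bs g_c)-\langle\bs\rho,\bs g_c\rangle
 =f(c)+\delta\sum_jm_j
 \le R^*(\bs\pi)+\delta\langle\bs\pi^\delta,\bs1\rangle .
\]

Define
$\bs\sigma=\sum_jm_j\bs\varphi_j/\langle\bs1,\bs\varphi_j\rangle\ge0$ and
$e=\mathcal E(\bs\pi^\delta)-\mathcal E(\bs\rho)$. For fixed $l$, the
numbers $m_j$ associated with the triples $(0,\chi_l\psi_k,0)$ add up to
$e\int_0^T\chi_l\,dt$. Thus $\int\sigma_t=e\sum_l\chi_l(t)=e$ for all $t$.
Likewise $\sigma_\ini$ and $\sigma_\fin$ have mass $e$, so
$\bs\sigma\in\mathscr S$. Finally,
\[
 \bs\rho+\bs\sigma-\bs\pi^\delta=\sum_j\bs\varphi_j
 \Big(\frac{m_j}{\langle\bs1,\bs\varphi_j\rangle}\,\bs1
 +\bs\rho-\bs\pi^\delta\Big).
\]
The $j$-th term has zero mass, support of diameter at most $2\delta$, and
total variation at most $2\langle\bs\pi^\delta,\bs\varphi_j\rangle$. Hence
$\|\bs\rho+\bs\sigma-\bs\pi^\delta\|
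\le4\delta\langle\bs\pi^\delta,\bs1\rangle$. It remains to let
$\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $R^*(\bs\pi)<\infty$, and take the sequence given by
Proposition~\ref{dense}. Since
$R(\bs\rho^{\bs g^n}+\bs\sigma^n)\le S(\bs\rho^{\bs g^n})$,
Lemma~\ref{lsc} yields $R(\bs\pi)\le R^*(\bs\pi)$. Hence $R=R^*$ on
$\mathscr S$, in every dimension. In particular $R$ and $I$ are convex. By
\eqref{locup} and Propositions~\ref{add} and~\ref{dense},
\begin{align*}
 &\lim_{\ve\downarrow0}\varliminf_NN^{-d}\log
 \mathbb Q^N\big(\bs\pi^N\in B_\ve(\bs\pi)\big)\\
 &\qquad=\lim_{\ve\downarrow0}\varlimsup_NN^{-d}\log
 \mathbb Q^N\big(\bs\pi^N\in B_\ve(\bs\pi)\big)=-R(\bs\pi)
\end{align*}
for all $\bs\pi\in\mathscr S$. By \eqref{PQ}, the same holds with
$\mathbb P^N$ and $I$ in place of $\mathbb Q^N$ and $R$. This is the weak
large deviation principle \cite[Thm.~4.1.11]{DZ}. With
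$c=\frac12\min\beta$ we have
$\mathbb E^N\exp\{cN^d\mathcal E(\bs\pi^N)\}\le2^{N^d}$, which gives
exponential tightness. The upper bound on closed sets and the compactness
of the level sets follow \cite[Lemma~1.2.18]{DZ}.

The infimum in \eqref{I} is attained by Lemma~\ref{lsc}. Since
$J\le\mathcal J$, the function \eqref{env} is not smaller than $I$, which
is lower semicontinuous. Since $J=\mathcal J$ on the paths
$\bs\rho^{\bs g}$, the upper limit of \eqref{env} along
$\bs\rho^{\bs g^n}+\bs\sigma^n$ is at most $I(\bs\pi)$. This proves the
last statement.
\end{proof}

\section{Large deviations for KMP model with microcanonical initial data}
\label{s:micro}

When the total energy is prescribed, the hidden energy is paid for through
the entropy lost by the rest of the system.

\begin{theorem}
Let $d\ge3$ and $e>0$, and let $\xi(0)$ be uniformly distributed on the
simplex $\{\sum_x\xi_x=eN^d\}$. Then $\bs\pi^N$ satisfies a large deviation
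principle on $\mathscr S$ with speed $N^d$. The rate function is good,
equals $+\infty$ if $\mathcal E(\bs\pi)\ne e$, and otherwise is given by
\[
 I_e(\bs\pi)=\inf\Big\{\int\log\frac e{\rho_\ini}+J(\bs\rho)\,:\
 \bs\rho\in\mathscr B,\ \bs\rho\le\bs\pi\Big\}.
\]
\end{theorem}

\begin{proof}
Take $\beta=1/e$. Under $\mathbb P^N$ the configuration
$e\,\xi(0)/\mathcal E(\bs\pi^N)$ is uniform on the simplex. By linearity,
the law under consideration is that of $e\,\bs\pi^N/\mathcal E(\bs\pi^N)$.
This map is continuous on $\{\mathcal E>0\}$, a set of full probability
that contains $\{I<\infty\}$. By the contraction principle, the rate of a
path $\bs\pi$ with energy $e$ is $\inf_{\lambda>0}I(\lambda\bs\pi)$. Since
$J(\lambda\bs\rho)=J(\bs\rho)$, we have
$I(\lambda\bs\pi)=I_e(\bs\pi)+\lambda-1-\log\lambda$, which is minimal at
$\lambda=1$.
\end{proof}

\section{Asymptotic probability of regular paths}\label{s:reg}

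We finally determine when the prediction \eqref{mft} is correct. Given a
regular path $\rho$ with field $b$, set
\[
 a=\frac1\rho-b,\qquad g=-\partial_tb-\Delta b+2\rho|\nabla b|^2,\qquad
 \bs g=(a_0,g,b_T).
\]
By \eqref{field}, the pair $(a,b)$ solves \eqref{ham}, although $\bs g$
need not be positive. Define
\begin{equation}\label{kappa}
 \kappa(\rho)=\min_\T a_0+\int_0^T\min_\T g_t\,dt+\min_\T b_T .
\end{equation}
Adding a function $c(t)$ to $b$ adds the triple $(-c(0),-c',c(T))$ to
$\bs g$. This changes neither $\kappa(\rho)$ nor
$\langle\bs\pi,\bs g\rangle$ for $\bs\pi\in\mathscr S$.

\begin{theorem}\label{crit}
Let $\rho$ be a regular path. Then $I(\bs\rho)=\mathcal I(\rho)$ if
$\kappa(\rho)\ge0$, and $I(\bs\rho)<\mathcal I(\rho)$ if $\kappa(\rho)<0$.
\end{theorem}

\begin{proof}
Assume $\kappa(\rho)\ge0$. Add to $b$ the $C^1$ function $c$ with
$c(0)=\min a_0$ and $c'(t)=\min g_t$. After this change $\bs g\ge0$, so
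$a,b\ge0$ by the maximum principle. The identity
$J(\bs\rho)=\mathcal J(\rho)$ and the inequality \eqref{tangent} were
derived only from \eqref{ham} and from $\rho b\in C^1(\Omega;[0,1])$, so
they hold here as well. For $\bs v\le0$, \eqref{tangent} gives
$S(\bs\rho\,\ee^{\bs v})\ge S(\bs\rho)$. Thus $R(\bs\rho)=S(\bs\rho)$, that
is, $I(\bs\rho)=\mathcal I(\rho)$.

Assume now $\kappa(\rho)<0$. There is a regular path $\sigma$ with unit
energy and $\langle\bs\sigma,\bs g\rangle<0$. Indeed, take $\sigma_t$
proportional to $\ee^{-ng_t}$ with $n$ large, and interpolate, in short
intervals near $0$ and $T$, with the probability densities proportional to
$\ee^{-na_0}$ and $\ee^{-nb_T}$. For small $\ve$ the path
$\rho^\ve=\rho-\ve\sigma$ is regular. We have
\[
 \mathcal J(\rho^\ve)=\max_B\iint\big[-B(\partial_t\rho^\ve-\Delta\rho^\ve)
 -(\rho^\ve)^2|\nabla B|^2\big],
\]
and the maximum is attained at the field of $\rho^\ve$, which can be chosen
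smooth in $\ve$. Therefore
\begin{align*}
 \frac d{d\ve}\Big[\mathcal J(\rho^\ve)-\int\log\rho^\ve_0\Big]_{\ve=0}
 &=\iint\big[b(\partial_t\sigma-\Delta\sigma)
 +2\rho\sigma|\nabla b|^2\big]+\int\frac{\sigma_0}{\rho_0}\\
 &=\langle\bs\sigma,\bs g\rangle<0 .
\end{align*}
Using $\bs\rho^\ve\le\bs\rho$, with $\ve>0$ small, as a competitor in
\eqref{I}, we get $I(\bs\rho)<\mathcal I(\rho)$.
\end{proof}

As an example, take $\beta=1$ and let $\rho_t=\gamma$ for all $t$, where
$\gamma$ is smooth, positive and not constant. Then $a=b=1/(2\gamma)$ and
$g=\Delta\log\gamma/(2\gamma)$. By Theorem~\ref{crit},
\[
 I(\bs\rho)=H(\gamma)+\frac T4\int|\nabla\log\gamma|^2
 \quad\Longleftrightarrow\quad
 T\le\frac2{\max\gamma\,\cdot\,\max(-\gamma^{-1}\Delta\log\gamma)} .
\]
On the other hand, the constant path $\min\gamma$ is a competitor in
\eqref{I}, so that for every $T$
\[
 I(\bs\rho)\le\int\gamma-1-\log\min\gamma .
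\]
For $d\ge3$ the cost of holding the profile $\gamma$ is thus bounded in
time, whereas the predicted cost grows linearly.

The last statement collects what our argument gives in all dimensions. Its
first item applies to every regular path sufficiently close in $C^\infty$
to a smooth positive solution of the heat equation, since for such a
solution $\kappa=1/\max\rho_0$.

\begin{theorem}
Let $d\ge1$.
\begin{itemize}
\item[(i)] If $\rho$ is a regular path with $\kappa(\rho)>0$, then
\[
 \lim_{\ve\downarrow0}\varlimsup_{N\to\infty}N^{-d}\log
 \mathbb P^N\big(\bs\pi^N\in B_\ve(\bs\rho)\big)=-\mathcal I(\rho),
\]
and the same holds with $\varliminf$ in place of $\varlimsup$.
\item[(ii)] If $\bs f$ is smooth and
$\max(f_\ini-\beta)+\int_0^T\max f_t\,dt+\max f_\fin<0$, then
\[
 \lim_{N\to\infty}N^{-d}\log\mathbb E^N\,
 \ee^{N^d\langle\bs\pi^N,\bs f\rangle}
 =\max_{\rho\text{ regular}}
 \big\{\langle\bs\rho,\bs f\rangle-\mathcal I(\rho)\big\},
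\]
and the maximizer is unique.
\end{itemize}
\end{theorem}

\begin{proof}
If the sum of minima in \eqref{kappa} is strictly positive for a smooth
triple $\bs g$, there is a smooth $c$ such that
$\bs g+(-c(0),-c',c(T))\in\mathscr G$. In case (i) we may thus assume
$\bs g\in\mathscr G$. Then $a,b>0$ by the maximum principle, and
$\bs\rho=\bs\rho^{\bs g}$ by Lemma~\ref{opt}. Since
$R^*(\bs\rho)\ge F(\bs g)-\langle\bs\rho,\bs g\rangle=S(\bs\rho)$, the
claim follows from \eqref{locup}, from Lemma~\ref{tilt} applied to the sure
event, and from \eqref{PQ}.

In case (ii) apply the same normalization to $\bs g=(\beta,0,0)-\bs f$. By
\eqref{PQ} and Theorem~\ref{laplace}, the limit is
$\int\log\beta-F(\bs g)$. We conclude by Lemma~\ref{opt}, recalling that
$J\le\mathcal J$ with equality at $\bs\rho^{\bs g}$.
\end{proof}

\appendix
\section{}\label{app}

We prove Proposition~\ref{exist}, obtaining the a priori bound by the
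method of Amann and Crandall \cite{AC}. Fix $q>d+2$. For $\tau\le T$ let
$W_\tau$ be the space of functions $z$ on $(0,\tau)\times\T$ such that $z$,
$\partial_tz$, $\nabla z$ and $\nabla^2z$ belong to $L^q$. We use the
following classical facts, see \cite[Ch.~II--IV]{LSU}. Bounded sets of
$W_\tau$ have $z$ and $\nabla z$ bounded in a H\"older space. Moreover,
with constants independent of $\tau\le T$,
\begin{equation}\label{Lq}
 \|z\|_{W_\tau}\le C\big(\|\partial_tz-\Delta z\|_q+\|z_0\|_{C^2}\big),
 \qquad\|\nabla z\|_{2q}^2\le C\|z\|_\infty\|z\|_{W_\tau}.
\end{equation}

Let $\mathscr K=\{m\in C(\Omega):0\le m\le1/\min g_\ini\}$. For
$m\in\mathscr K$ and $\lambda\in[0,1]$ consider
\[
 \partial_ta^\lambda=\Delta a^\lambda-2m|\nabla a^\lambda|^2+\lambda g,
 \qquad a^\lambda_0=\lambda g_\ini .
\]
A contraction argument for the Duhamel formula in $C([0,\tau];C^1(\T))$
gives a unique local solution. It belongs to $W_\tau$, and it can be
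continued as long as its $C^1$ norm stays bounded. Clearly $a^0=0$.

Suppose that $a^\lambda$ exists on $[0,T]$, and let
$z=a^{\lambda+\delta}-a^\lambda$ on an interval $[0,\tau]$ on which
$a^{\lambda+\delta}$ exists. Then
\[
 \partial_tz=\Delta z-2m(\nabla z+2\nabla a^\lambda)\cdot\nabla z+\delta g,
 \qquad z_0=\delta g_\ini .
\]
We read this equation, and the one for $a^\lambda$, as linear equations
with bounded drift. With $C_0=\max g_\ini+T\max g$, the maximum principle
gives $0\le z\le C_0\delta$ and $\lambda\min g_\ini\le a^\lambda\le C_0$.
By \eqref{Lq},
\[
 \|z\|_{W_\tau}
 \le C\big(\|\nabla z\|_{2q}^2+\|\nabla a^\lambda\|_{2q}^2+1\big)
 \le C_1\big(\delta\|z\|_{W_\tau}+\|a^\lambda\|_{W_T}+1\big),
\]
where $C_1$ does not depend on $m$, $\lambda$, $\delta$ or $\tau$. Choose
$\delta=1/n$ with an integer $n\ge2C_1$. Then $\|z\|_{W_\tau}$ is bounded
uniformly in $\tau$, so $a^{\lambda+\delta}$ exists on $[0,T]$. After $n$
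steps we obtain $a[m]:=a^1\ge\min g_\ini$, bounded in $W_T$ uniformly in
$m\in\mathscr K$. Reversing time, we obtain in the same way a solution
$b[m]\ge\min g_\fin$ of the second equation in \eqref{ham}, with $m$ in
place of $\rho$.

The map $m\mapsto1/(a[m]+b[m])$ sends the closed convex set $\mathscr K$
into a compact subset of itself. It is continuous: if $m^n\to m$, then
$a[m^n]$ is relatively compact in $C([0,T];C^1(\T))$, every limit point
equals $a[m]$ by uniqueness, and the same holds for $b$. Schauder's fixed
point theorem thus provides a solution of \eqref{ham}. The terms
$\rho|\nabla a|^2$ and $\rho|\nabla b|^2$ are H\"older continuous, and
repeated use of the Schauder estimates for the heat equation shows that
$a,b\in C^\infty(\Omega)$.

\begin{thebibliography}{99}

\bibitem{AC} Amann H., Crandall M.G.;
\emph{On some existence theorems for semi-linear elliptic equations},
Indiana Univ. Math. J. 27, 779--790 (1978).

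\bibitem{BBBC} Basile G., Benedetto D., Bertini L., Caglioti E.;
\emph{Asymptotic probability of energy increasing solutions to the
homogeneous Boltzmann equation}, arXiv preprint (2022).

\bibitem{MFT} Bertini L., De Sole A., Gabrielli D., Jona-Lasinio G.,
Landim C.; \emph{Macroscopic fluctuation theory},
Rev. Mod. Phys. 87, 593--636 (2015).

\bibitem{BGL} Bertini L., Gabrielli D., Lebowitz J.L.;
\emph{Large deviations for a stochastic model of heat flow},
J. Stat. Phys. 121, 843--885 (2005).

\bibitem{DFG} De Masi A., Ferrari P.A., Gabrielli D.;
\emph{Hidden temperature in the KMP model}, arXiv:2310.01672 (2023).

\bibitem{DZ} Dembo A., Zeitouni O.;
\emph{Large Deviations Techniques and Applications}, second edition,
Springer, New York (1998).

\bibitem{GS} Giardin\`a C., Sasamoto T.;
\emph{Path space large deviation on a lattice for interacting particle
systems}, arXiv:2610.33524 (2026).

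\bibitem{He1} Heydecker D.;
\emph{Large deviations of Kac's conservative particle system and energy
non-conserving solutions to the Boltzmann equation: a counterexample to
the predicted rate function}, arXiv:2103.14550 (2021).

\bibitem{He2} Heydecker D.;
\emph{Pathological large deviations of the KMP process in dimension
$d\ge2$}, arXiv:2605.26652 (2026).

\bibitem{KL} Kipnis C., Landim C.;
\emph{Scaling Limits of Interacting Particle Systems},
Springer, Berlin (1999).

\bibitem{KMP} Kipnis C., Marchioro C., Presutti E.;
\emph{Heat flow in an exactly solvable model},
J. Stat. Phys. 27, 65--74 (1982).

\bibitem{KOV} Kipnis C., Olla S., Varadhan S.R.S.;
\emph{Hydrodynamics and large deviation for simple exclusion processes},
Comm. Pure Appl. Math. 42, 115--137 (1989).

\bibitem{LSU} Ladyzhenskaya O.A., Solonnikov V.A., Ural'tseva N.N.;
\emph{Linear and Quasi-linear Equations of Parabolic Type},
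Amer. Math. Soc., Providence (1968).

\bibitem{La} Landes R.;
\emph{On the existence of weak solutions for quasilinear parabolic
initial-boundary value problems},
Proc. Roy. Soc. Edinburgh A 89, 217--237 (1981).

\bibitem{MMS} Mallick K., Moriya H., Sasamoto T.;
\emph{Exact solutions to macroscopic fluctuation theory through classical
integrable systems}, arXiv:2404.16434 (2024).

\bibitem{PRV} Peletier M.A., Redig F., Vafayi K.;
\emph{Large deviations in stochastic heat-conduction processes provide a
gradient-flow structure for heat conduction}, arXiv:1403.4994 (2014).

\bibitem{TKL} Tailleur J., Kurchan J., Lecomte V.;
\emph{Mapping out of equilibrium into equilibrium in one-dimensional
transport models}, arXiv:0809.0709 (2008).

\end{thebibliography}
\end{document}
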